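\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[top=1in,bottom=1in,left=1.2in,right=1.2in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\del}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{On the Vlasov-Poisson-Boltzmann equation\\ far from Maxwellian in a periodic slab}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the hard-sphere Vlasov-Poisson-Boltzmann system, with one periodic space variable and three velocity variables, has global bounded solutions for all bounded initial data with a polynomial velocity tail, and that these solutions converge exponentially fast to the Maxwellian. We assume no smallness, no truncation of the collision kernel and no a priori bound. The Boltzmann equation without a field is included.
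\end{abstract}

\section{Introduction}

This paper concerns the relaxation of a collisional plasma from initial states of arbitrary size. The particles move in three dimensions, repel each other through the Coulomb force and collide as hard spheres. Their distribution $f(t,x,v)\ge0$ depends on a single space coordinate $x\in\T=\R/\mathbb Z$ and on the velocity $v=(v_1,v_\perp)\in\R^3$. It obeys the Vlasov-Poisson-Boltzmann (VPB) equation
\begin{equation}\label{VPB}
\del_tf+v_1\del_xf+E\,\del_{v_1}f=Q(f,f),\qquad f|_{t=0}=f_0,
\end{equation}
in which the field is determined by
\begin{equation}\label{poisson}
\del_xE=\kappa(\rho-m),\qquad \int_\T E\,dx=0,\qquad \rho=\int_{\R^3}f\,dv .
\end{equation}
Here $m=\iint f_0\,dxdv>0$ and $\kappa\ge0$. The choice $\kappa=0$ gives the Boltzmann equation. The collision operator is $Q(f,f)=Q^+(f,f)-\nu[f]f$, where
\[
Q^+(f,g)=\frac1{4\pi}\int_{\R^3}\int_{S^2}|v-v_*|f(v')g(v_*')\,d\sigma dv_*,\qquad
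\nu[f]=\int_{\R^3}|v-w|f(w)\,dw,
\]
and $v',v'_*=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$. Since $m$ and $\kappa$ are arbitrary, nothing is lost by fixing the period and the size of the spheres. A Galilean change of frame lets us assume $\iint vf_0\,dxdv=0$. The equilibrium with the same mass, momentum and energy as $f_0$ is then
\begin{equation}\label{M}
M(v)=\frac{m\,e^{-|v|^2/2T}}{(2\pi T)^{3/2}},\qquad
3mT=\iint|v|^2f_0\,dxdv+\frac1\kappa\int_\T E(0,x)^2\,dx ,
\end{equation}
with zero field. The last integral is omitted when $\kappa=0$.

Exponential convergence to the Maxwellian in the presence of a self-consistent field was proved by Guo \cite{G1} for the periodic VPB system, and by Hwang and Jang \cite{HJ} for the Vlasov-Poisson-Fokker-Planck system, both in a periodic box and in the whole space. These results concern small smooth perturbations. In the Fokker-Planck model the collision operator is linear and describes a heat bath; see \cite{BDo,HT,GH} for further work on its long-time behavior. We consider the closed system, in which the particles have to thermalize each other. There the step from small to large data meets the regularity problem for the Boltzmann equation.

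For large data, Desvillettes and Villani \cite{DV} proved that solutions of the Boltzmann equation converge faster than any power of time, and Gualdani, Mischler and Mouhot \cite{GMM} made the rate exponential for hard spheres. Both theorems are conditional: they assume bounds on derivatives of the solution that are uniform in time. Global bounded solutions are known under some form of smallness, for instance for weakly inhomogeneous data \cite{AEP} or for data with small relative entropy \cite{DHWY}. For general data one has renormalized solutions \cite{DL1,L} and convergence along subsequences of times \cite{DD,L}. This gives no rate and does not identify the limiting temperature.

We also recall the existence theory in one space variable. Global solutions of discrete velocity models were obtained by Tartar \cite{Ta} and Bony \cite{Bo}. For continuous velocities, Arkeryd \cite{A2} and Cercignani \cite{Ce1} treated large data with kernels truncated at small relative velocities, and Cercignani \cite{Ce2} later studied weak solutions without this truncation. Biryuk, Craig and Panferov \cite{BCP} constructed global strong solutions for bounded kernels with a relative velocity cutoff. These results on strong solutions do not cover hard spheres.

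To our knowledge, neither global boundedness nor a rate of convergence has been proved for general large solutions of \eqref{VPB}, even when $\kappa=0$. Our purpose is to prove both. The precise statements are given in Section \ref{s2}.

\section{Notations and Main Results}\label{s2}

We write $\jb v=(1+|v|^2)^{1/2}$ and
\begin{gather*}
\|f\|_p:=\operatorname*{ess\,sup}\,\jb v^p|f|,\qquad L^\infty_p:=\{f:\|f\|_p<\infty\},\\
\Lambda:=\del_t+v_1\del_x+E\del_{v_1},\qquad
\varphi[f](v):=\int_{\R^3}|v_1-w_1|f(w)\,dw .
\end{gather*}
Lebesgue norms are written $\|\cdot\|_{L^r}$. The quantity $\varphi[f]$ is the flux of particles through a plane moving with velocity $v_1$. For $f\geq0$ we have $\varphi[f]\le\nu[f]$. With $\omega:=\kappa m$, equation \eqref{poisson} gives
\begin{equation}\label{E}
|E|\le\omega,\qquad \del_xE\ge-\omega .
\end{equation}

\begin{definition}[Strong solution]
Let $q>6$. A strong solution is a nonnegative distributional solution of \eqref{VPB}--\eqref{poisson} that is weakly continuous in time and bounded in $L^\infty_q$ on compact time intervals.
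\end{definition}

The field of a strong solution is Lipschitz in $x$. Hence the characteristics $\dot X=V_1$, $\dot V=(E(t,X),0,0)$ form a measure-preserving flow, and Duhamel's formula holds along almost every one of them. Mass, momentum and total energy are conserved.

\begin{definition}[Collision rate and dissipation]
Let $d\mu=\frac1{4\pi}|v-v_*|\,d\sigma dv_*dv$ and
\[
d(f):=\frac14\int(f'f'_*-ff_*)\log\frac{f'f'_*}{ff_*}\,d\mu .
\]
For a time interval $J$ we put
\begin{gather*}
\D_J:=\int_J\!\int_\T d(f)\,dxdt,\qquad
\mathcal R_J:=\int_J\!\int_\T\!\int ff_*\,d\mu dxdt,\\
\Delta_J:=\int_J\!\int_\T\!\int|f'f'_*-ff_*|\,d\mu dxdt .
\end{gather*}
\end{definition}

Clearly $\|Q(f,f)\|_{L^1(J\times\T\times\R^3)}\le\Delta_J$. The $H$-theorem and the conservation laws give, for every $t$,
\begin{equation}\label{H}
\iint f(t)\big(1+|v|^2+|\log f(t)|\big)\,dxdv+\D_{[0,t]}\le C .
\end{equation}
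A constant is called \emph{basic} if it depends only on $q,m,T,\kappa$ and an upper bound for $\iint f_0\log f_0$. The constant in \eqref{H} is basic. So are all constants in Sections \ref{s3} and \ref{s4}, including those implied by $\lesssim$, unless another dependence is indicated.

We use the following published facts.
\begin{itemize}
\item[(F1)] Carleman's representation \cite{Ca,V}:
\[
Q^+(f,g)(v)=Q^+(g,f)(v)=\frac1\pi\int_{\R^3}\frac{f(v+y)}{|y|}\int_{y^\perp}g(v+z)\,dz\,dy .
\]
The measure $|y|^{-1}dz\,dy=\delta(y\cdot z)\,dydz$ is symmetric in $y$ and $z$.
\item[(F2)] If $F(v)\ge0$ has finite positive mass, finite energy and $d(F)=0$, then $F$ is a Maxwellian \cite{CIP,V}. Moreover $d(F)$ is a convex and weakly lower semicontinuous function of $F\otimes F$.
\item[(F3)] Velocity averaging \cite{DL2}: suppose $(\del_t+v_1\del_x)h_n=\del_{v_1}a_n+b_n$, with $h_n,a_n,b_n$ bounded in $L^2_{loc}$. Then $\int h_n\psi\,dv$ is precompact in $L^2_{loc}$ for every $\psi\in C_c^\infty(\R^3)$.
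\item[(F4)] Regularity of the gain term \cite{L,BDe}: $\|\nabla_vQ^+(f,g)\|_{L^2_v}\le C\|\jb vf\|_{L^2_v}\|\jb vg\|_{L^2_v}$.
\item[(F5)] The operator $Kh:=2Q^+(M,h)-\nu[h]M$ is compact on $L^2(M^{-1}dv)$. The operator $\nu[M]-K$ is symmetric and nonnegative on this space, with kernel $\operatorname{Span}\{M,vM,|v|^2M\}$ \cite{CIP}.
\end{itemize}

Our first theorem gives global solutions with a bound that is uniform in time.

\begin{theorem}\label{thm1}
Let $\kappa\ge0$ and $q>6$, and let $f_0\in L^\infty_q$ be nonnegative and not identically zero. Then \eqref{VPB}--\eqref{poisson} has a global strong solution, and every strong solution satisfies
\begin{equation}\label{unif}
\sup_{t\ge0}\|f(t)\|_q\le C\,(1+\|f_0\|_q)
\end{equation}
with a basic constant $C$. The strong solution is unique if $\kappa=0$ or if $\jb v^2\nabla_{x,v}f_0\in L^1$.
\end{theorem}

The second theorem gives the convergence to equilibrium.

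\begin{theorem}\label{thm2}
Let $6<p<q$. There is $\lambda>0$, depending only on $p,m,T,\kappa$, such that every global strong solution satisfies
\begin{equation}\label{decay}
\|f(t)-M\|_p+\|E(t)\|_{L^\infty}\le C_f\,e^{-\lambda t},\qquad t\ge0,
\end{equation}
for some $C_f<\infty$.
\end{theorem}

\begin{remark}
The datum may be discontinuous and may contain vacuum. The rate $\lambda$ does not depend on its size, apart from the conserved quantities. Our proof of \eqref{decay} uses compactness, so $\lambda$ is not explicit.
\end{remark}

\begin{remark}
These are solutions of the three-dimensional system that do not depend on $x_2$ and $x_3$. The symmetry is essential in Section \ref{s3}, and we make no claim about general three-dimensional data. The hard-sphere kernel is also used in an essential way, because it has the same homogeneity as the flux $\varphi$.
\end{remark}

The proof of Theorem \ref{thm1} has two parts. First, an interaction functional counts how often particles pass each other, and so bounds the integral of $\varphi$ along characteristics. Such functionals go back to Glimm \cite{Gl} and Bony \cite{Bo}. The idea of combining them with the entropy dissipation is due to Cercignani \cite{Ce1}. Our functional is an angle in the relative phase plane, which makes it compatible with the Coulomb force. It is not conserved by collisions, but the error is of lower order than the quantity it controls. Second, we prove the pointwise inequality \eqref{gain}, which bounds the gain term by $\|f\|_{L^\infty}$ times the sum of a small multiple of $\nu$ and a large multiple of $\varphi$. The loss term absorbs the first summand and the interaction functional controls the second. Polynomial tails are handled as in \cite{Ca,A1,GMM}. In the proof of Theorem \ref{thm2}, the passage from weak to uniform convergence is in the spirit of \cite{G2}.

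\section{Interaction estimates}\label{s3}

Throughout Sections \ref{s3} and \ref{s4}, $f$ is a strong solution and $J=[t_0,t_1]$ is an interval with $|J|\le1$. We first bound the number of collisions from above. We then show that every characteristic meets a definite amount of gas.

\subsection{The collision rate}

For a function $h(t,x,v)$ we set
\[
|h|_J:=\sup_{t\in J}\|h(t)\|_{L^1},\qquad
[h]_J:=\sup_{t\in J}\|\jb vh(t)\|_{L^1}+\|\Lambda h\|_{L^1(J\times\T\times\R^3)} .
\]

\begin{lemma}\label{inter}
Let $g,h\ge0$ be bounded in $L^\infty_p$ on $J$ for some $p>6$, and let $\Lambda g,\Lambda h\in L^1$. Then
\begin{equation}\label{bil}
\int_J\iint g\,\varphi[h]\,dxdvdt\le C\big(|g|_J[h]_J+|h|_J[g]_J\big).
\end{equation}
Moreover, along almost every characteristic,
\begin{equation}\label{flux}
\int_J\varphi[h](t,X(t),V(t))\,dt\le C\big(\jb{V(t_0)}|h|_J+[h]_J\big).
\end{equation}
The constant $C$ depends only on $\omega$.
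\end{lemma}

\begin{proof}
For two points $(x,v)$ and $(y,w)$ of phase space, put
\[
z=x-y\in[-\tfrac12,\tfrac12),\qquad \xi=v_1-w_1,\qquad a=E(t,x)-E(t,y).
\]
By \eqref{E} we have $az\ge-\omega z^2$. Take $\chi\in C_c^\infty(-\frac12,\frac12)$ with $0\le\chi\le1$ and $\chi(0)=1$. Define
\[
\gamma(z,\xi)=\chi(z)\arctan\frac\xi z,
\]
extended periodically in $z$. This function is bounded and jumps by $\pi\operatorname{sign}\xi$ across $z=0$. Off this line its gradient is locally integrable. Hence $\gamma\in BV_{loc}$, and
\begin{equation}\label{angle}
\begin{split}
\xi\del_z\gamma+a\del_\xi\gamma
&=\pi|\xi|\delta(z)+\chi\,\frac{az-\xi^2}{z^2+\xi^2}+\xi\chi'\arctan\frac\xi z\\
&\ge\pi|\xi|\delta(z)-C(1+|\xi|).
\end{split}
\end{equation}

We test the equation of $g(t,x,v)h(t,y,w)$ against a mollification of $\gamma$. The images of $g\otimes h$ and $a\,g\otimes h$ in the $(z,\xi)$-plane are convolutions of bounded integrable functions. They are therefore continuous, and they are $O(\jb\xi^{2-p})$. So the mollification can be removed, and we obtain
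\[
\Big[\int\gamma\,g\otimes h\Big]_{t_0}^{t_1}
=\int_J\int(\xi\del_z\gamma+a\del_\xi\gamma)\,g\otimes h
+\int_J\int\gamma\,(\Lambda g\otimes h+g\otimes\Lambda h).
\]
Together with \eqref{angle} and $|\gamma|\le\pi/2$, this proves \eqref{bil}.

Now let $g$ solve $\Lambda g=0$, with $g(t_0)\ge0$ bounded and supported in $|v|\le\ell$. Then $|g|_J=\|g(t_0)\|_{L^1}$ and $[g]_J\lesssim(1+\ell)\|g(t_0)\|_{L^1}$. The left side of \eqref{bil} equals the integral of $g(t_0)$ against the left side of \eqref{flux}. Since $g(t_0)$ is arbitrary, \eqref{flux} follows by taking $\ell=1,2,4,\dots$
\end{proof}

\begin{proposition}\label{rate}
We have $\mathcal R_J\lesssim1+\D_J$ and $\Delta_J\lesssim\D_J^{1/2}+\D_J$.
\end{proposition}

\begin{proof}
The inequality $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$ and the Cauchy-Schwarz inequality give
\begin{equation}\label{CS}
\Delta_J\le2(\mathcal R_J\D_J)^{1/2}.
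\end{equation}
Let $k=(v-v_*)/|v-v_*|$. The map $(v,v_*,\sigma)\mapsto(v',v'_*,k)$ preserves $d\mu$, and the mean of $|\sigma_1|$ over $S^2$ is $\frac12$. Hence at each $(t,x)$
\[
\frac12\int ff_*\,d\mu=\int f'f'_*|k_1|\,d\mu
\le\int f\varphi[f]\,dv+\int|f'f'_*-ff_*|\,d\mu .
\]
We integrate in $(t,x)$ and apply \eqref{bil} with $g=h=f$. Since $|f|_J=m$ and $[f]_J\le C+\Delta_J$, we obtain $\mathcal R_J\lesssim1+\Delta_J$. As $\mathcal R_J$ is finite, both claims follow from \eqref{CS}.
\end{proof}

\subsection{A lower bound for the collision frequency}

\begin{proposition}\label{depth}
There are basic constants $\epsilon_0,c_0>0$ such that, if $|J|=1$ and $\D_J\le\epsilon_0$, then along almost every characteristic
\begin{equation}\label{opt}
\int_J\nu[f](t,X(t),V(t))\,dt\ge c_0 .
\end{equation}
\end{proposition}

\begin{proof}
We first find particles that move fast in both directions. Put $A=4+\omega$ and $Y(F)=\int F(1+|v|^2+|\log F|)\,dv$. For each $C_*$ there is $\delta>0$ such that, for $F(v)\geq0$,
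\begin{equation}\label{tails}
\int F\,dv\ge\frac m4,\quad Y(F)\le C_*,\quad d(F)\le\delta
\quad\Longrightarrow\quad\int_{\pm v_1\ge A}F\,dv\ge\delta .
\end{equation}
Indeed, a sequence of counterexamples would have a weak $L^1$ limit of mass at least $m/4$. By (F2) this limit would be a Maxwellian, yet it would vanish on a half-space.

By \eqref{H}, the densities $\rho(t)$ are equi-integrable. We may thus choose a basic $C_*$ such that, at every time, the set $\{x:Y(f)>C_*\}$ carries mass at most $m/4$. The set $\{x:\rho\ge m/4,\ Y(f)\le C_*\}$ then carries mass at least $m/2$, so its measure is at least $m/2C_*$. Pick $t_*\in[t_0,t_0+\frac12]$ with $\int d(f(t_*))\,dx\le2\epsilon_0$. If $\epsilon_0$ is small, \eqref{tails} yields a basic $c_1>0$ such that
\[
m_\pm:=\iint_{\pm v_1\ge A}f(t_*)\,dxdv\ge c_1 .
\]

These particles have to cross every characteristic. Let $\zeta$ solve $\Lambda\zeta=0$ with $\zeta(t_*)=\one_{v_1\ge A}$, and put $h=\zeta f$. Then $\Lambda h=\zeta Q(f,f)$, so $\|h(t)\|_{L^1}$ differs from $m_+$ by at most $\Delta_J$. Let $g\ge0$ solve $\Lambda g=0$, where $g(t_*)$ is bounded, has mass one and has compact support in $\{v_1\le0\}$. On $J_*=[t_*,t_*+\frac12]$, we have $w_1-v_1\ge4$ on the support of $g(t,x,v)h(t,y,w)$.

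We test this product against the fractional part of $y-x$, which lies in $[0,1)$ and has derivative $1-\delta(y-x)$. As in Lemma \ref{inter}, we get
\[
\int_{J_*}\iint g\,\varphi[h]\ge2(m_+-\Delta_J)-(m_++\Delta_J)-\Delta_J=m_+-4\Delta_J .
\]
By Proposition \ref{rate}, the right side is at least $c_1/2$ for small $\epsilon_0$. Since $\varphi[h]\le\nu[f]$ and $g(t_*)$ is arbitrary, \eqref{opt} holds for almost every characteristic with $V_1(t_*)\le0$. The case $V_1(t_*)\ge0$ is symmetric.
\end{proof}

\section{Pointwise estimates}\label{s4}

\subsection{The gain term}

In this subsection functions depend on the velocity only. Given $v$ and $s\in(0,1)$, we write $f^s(w)=f(w)\one_{|w|\le s|v|}$.

\begin{lemma}\label{gainlem}
Let $f,g\ge0$, $0<\eta\le\frac12$ and $p>6$.
\begin{enumerate}
\item[(i)] We have
\begin{equation}\label{gain}
Q^+(f,f)\le\|f\|_{L^\infty}\big(4\eta\,\nu[f]+2\eta^{-2}\varphi[f]\big).
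\end{equation}
\item[(ii)] For every $\theta>\frac4{p-2}$ there is $s\in(0,1)$ such that, whenever $g(w)\le|w|^{-p}$,
\[
2|v|^p\,Q^+(f^s,g)(v)\le\theta\,\nu[f](v).
\]
\item[(iii)] We have $Q^+(f,g)(v)\le2\|g\|_3\int|v-w|^{-1}f(w)\,dw$, and
\[
\int\big(|v-w|^{-1}+\jb w\big)f(w)\,dw\le C_p\,\eta^{1/2}\|f\|_p+3\eta^{-2}\varphi[f](v).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We use (F1) and put $r=\max(|y|,|z|)$. On the region $|y_1|\ge\eta r$, the point $z$ lies in a disc of radius $|y_1|/\eta$. Bounding $f(v+z)$ by its supremum, we see that this region contributes at most
\[
\eta^{-2}\|f\|_{L^\infty}\int\frac{y_1^2}{|y|}f(v+y)\,dy\le\eta^{-2}\|f\|_{L^\infty}\varphi[f](v).
\]
By symmetry the same bound holds for the region $|z_1|\ge\eta r$.

In the remaining region we may assume $|z|\le|y|$, at the cost of a factor two. Then $|y_1|<\eta|y|$, so the linear function $z_1$ has slope at least $\sqrt{1-\eta^2}$ on the plane $y^\perp$. The set $\{z\in y^\perp:|z|\le|y|,\ |z_1|<\eta|y|\}$ therefore has area at most $4\eta|y|^2/\sqrt{1-\eta^2}\le5\eta|y|^2$. This region contributes at most $\frac{10}\pi\eta\|f\|_{L^\infty}\nu[f](v)$.

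(ii) If $|w|\le s|v|$, the plane through $v$ orthogonal to $w-v$ is at distance $b\ge(1-s^2)^{1/2}|v|$ from the origin. The integral of $|\cdot|^{-p}$ over this plane is $2\pi b^{2-p}/(p-2)$. Also $|v|\le|v-w|/(1-s)$. Hence (F1) gives
\[
2|v|^pQ^+(f^s,g)(v)\le\frac4{p-2}\,(1-s^2)^{1-p/2}(1-s)^{-2}\,\nu[f](v),
\]
and it suffices to take $s$ small.

(iii) The first bound holds because the integral of $\jb\cdot^{-3}$ over any plane is at most $2\pi$. For the second, note that $|v-w|^{-1}+\jb w\le3\eta^{-2}|v_1-w_1|$ on the set $\{|v_1-w_1|\ge\eta,\ |w|\le1/\eta\}$. On the complement we use $f\le\|f\|_p\jb w^{-p}$. In the strip $|v_1-w_1|<\eta$ we also use $|v-w|^{-1}\le|v_1-w_1|^{-1/2}|v_\perp-w_\perp|^{-1/2}$.
\end{proof}

We record some consequences. We have
\begin{equation}\label{split}
Q^+(f,f)\le2Q^+(f^s,f)+Q^+(f-f^s,f-f^s),
\end{equation}
and by (F1) the last term is at most $C_{s,p}\|f\|_p^2|v|^{4-2p}$. Using (ii) for large $v$ and (iii) for bounded $v$, we obtain for every $\theta>\frac4{p-2}$
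\begin{equation}\label{loc}
\jb v^pQ^+(f,f)\le\theta\|f\|_p\,\nu[f]+C_{\theta,p}\|f\|_p^2 .
\end{equation}
In particular $\|Q^+(f,g)\|_{p-1}\le C_p\|f\|_p\|g\|_p$ for functions of any sign. Since $Q^+(M-M^s,\jb\cdot^{-p})$ has Gaussian decay by (iii), part (ii) also gives
\begin{equation}\label{lintail}
\limsup_{|v|\to\infty}\frac{2\jb v^pQ^+(M,\jb\cdot^{-p})}{\nu[M]}\le\frac4{p-2}<1 .
\end{equation}

\subsection{The weighted supremum}

For $R\ge1$ we put
\[
W(v)=\max(R,|v|)^q,\qquad N(t)=\|Wf(t)\|_{L^\infty},\qquad N_J=\sup_{t\in J}N(t).
\]

\begin{proposition}\label{sup}
There are basic constants $R,C$ and $\epsilon,c\in(0,1)$ such that, if $\D_J\le\epsilon$, then
\begin{equation}\label{grow}
N_J\le C(N(t_0)+1).
\end{equation}
If in addition $|J|=1$, then
\begin{equation}\label{contr}
N(t_1)\le(1-c)N_J+C .
\end{equation}
\end{proposition}

\begin{proof}
Fix $\frac4{q-2}<\theta_0<\theta<1$, and let $s$ be given by Lemma \ref{gainlem}(ii) for $\theta_0$. Fix $\eta\in(0,\frac12]$ with $4\eta s^{-q}\le\theta-\theta_0$. With $c_0$ from Proposition \ref{depth}, fix $\delta>0$ so small that
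\begin{equation}\label{delta}
1-c:=(1+\delta)\big(\theta+(1-\theta)e^{-c_0}+\delta\big)<1 .
\end{equation}
We will choose $R$, two further parameters $B$ and $\eta_1$, and $\epsilon\le\min(\epsilon_0,\frac12)$, in this order. Implied constants do not depend on these four parameters. By Proposition \ref{rate}, $\Delta_J\lesssim\sqrt\epsilon$. We claim that along almost every characteristic
\begin{equation}\label{claim}
W\,Q^+(f,f)\le\theta N_J\,\nu[f]+r(t),\qquad\int_Jr\,dt\le\delta N_J+C ,
\end{equation}
where $r\geq0$.

\smallskip\noindent\emph{Times at which $|V(t)|\ge R$.}
We apply Lemma \ref{gainlem}(ii) to the first term in \eqref{split} and \eqref{gain} to the second. Since $f-f^s\le N_J(s|V|)^{-q}$, we obtain
\[
WQ^+(f,f)\le\theta N_J\nu[f]+2\eta^{-2}s^{-q}N_J\,\varphi[f-f^s].
\]
Assume $R\ge8(1+\omega)$, and let $\ell$ be the power of two with $\ell\le|V(t_0)|<2\ell$. Then $\ell\ge R/4$, and $|V|\ge\ell/2$ throughout $J$. Hence $f-f^s\le h_\ell:=\psi(\cdot/\ell)f$, where $\psi$ is a fixed smooth function with values in $[0,1]$ that vanishes for $|w|\le s/4$ and equals one for $|w|\ge s/2$. The energy bound gives
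\[
|h_\ell|_J\lesssim\ell^{-2},\qquad [h_\ell]_J\lesssim\ell^{-1}+\Delta_J .
\]
By \eqref{flux}, these times contribute at most
\begin{equation}\label{r1}
CN_J\big(R^{-1}+\sqrt\epsilon\,\big)
\end{equation}
to $\int_Jr$. We fix $R$ so large that the first term in \eqref{r1} is at most $\delta N_J/4$ and $e^{q\omega/R}\le1+\delta$.

\smallskip\noindent\emph{Times at which $|V(t)|<R$.}
If there are such times, then $|V|\le R+\omega$ on $J$. For $B\ge2$ let $h=(f-B\jb v^{-3})_+$. On the set $\{h>0\}$, either $\jb v>B^{1/6}$ or $f>B^{1/2}$. By \eqref{H}, this set carries mass at most $C/\log B$. Moreover
\[
|\Lambda h|\le\one_{h>0}\big(|Q(f,f)|+3\omega f\big).
\]
Interpolating with the energy, we get $[h]_J\lesssim(\log B)^{-1/2}+\sqrt\epsilon$. So \eqref{flux} yields
\[
\int_J\varphi[h]\,dt\lesssim R(\log B)^{-1/2}+\sqrt\epsilon,\qquad\int_J\varphi[f]\,dt\lesssim R .
\]
Now $Q^+(f,f)\le Q^+(h,h)+2Q^+(f,f-h)$. At the times considered $W=R^q$, and we have $R^q\|h\|_{L^\infty}\le N_J$, $\|f-h\|_3\le B$ and $\|f\|_q\lesssim N_J$. We apply \eqref{gain} to the first term, and Lemma \ref{gainlem}(iii) with parameter $\eta_1$ to the second:
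\[
WQ^+(f,f)\le\theta N_J\nu[f]+2\eta^{-2}N_J\varphi[h]+CBR^q\big(\eta_1^{1/2}N_J+\eta_1^{-2}\varphi[f]\big).
\]
These times contribute to $\int_Jr$ at most
\[
CN_J\big(R(\log B)^{-1/2}+BR^q\eta_1^{1/2}+\sqrt\epsilon\,\big)+CBR^{q+1}\eta_1^{-2}.
\]
Taking $B$ large, then $\eta_1$ small, then $\epsilon$ small proves \eqref{claim}.

\smallskip\noindent\emph{Conclusion.}
Along a characteristic, $W$ varies on $J$ by a factor of at most $e^{q\omega/R}\le1+\delta$. Let $t\in J$ and $\tau=\int_{t_0}^t\nu[f]\,dt'$. Duhamel's formula and \eqref{claim} give
\[
(Wf)(t,X(t),V(t))\le(1+\delta)\big(e^{-\tau}N(t_0)+\theta(1-e^{-\tau})N_J+\delta N_J+C\big).
\]
Since $(1+\delta)(\theta+\delta)<1$ and $N_J$ is finite, \eqref{grow} follows. If $|J|=1$ and $t=t_1$, then $\tau\ge c_0$ by Proposition \ref{depth}, and \eqref{contr} follows from \eqref{delta}.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{s5}

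\begin{proof}[Proof of Theorem \ref{thm1}]
\emph{The uniform bound.}
Let $f$ be a strong solution on some interval $[0,t_*]$. Call a time $t$ bad if $t<1$ or $\D_{[t-1,t]}>\epsilon$. By \eqref{H}, a family of bad times at mutual distances at least one has at most $1+C/\epsilon$ elements. So the bad times are covered by a basic number of intervals of length two. After subdividing, they are covered by a basic number of closed intervals $J$ with $|J|\le1$ and $\D_J\le\epsilon$.

Let $S(t)=\sup_{[0,t]}N$. Across each of these intervals, $1+S$ is multiplied by at most a basic constant, by \eqref{grow}. In a gap between them we have $N(t)\le(1-c)S(t)+C$, by \eqref{contr}. There $S$ cannot exceed the larger of $C/c$ and its value at the start of the gap. This proves \eqref{unif} on $[0,t_*]$, with a constant independent of $t_*$.

\smallskip\noindent\emph{Existence.}
In view of this bound, it suffices to construct a strong solution on a time interval whose length depends only on $q$, $\omega$ and $\|f_0\|_q$. Replace the kernel $|v-v_*|$ by $B_n=\min(|v-v_*|,n)$, and call the resulting operators $Q_n^+$ and $\nu_n$. Replace $f_0$ by smooth, nonnegative, compactly supported approximations of mass $m$ that are bounded in $L^\infty_q$.

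In (F1) we have $|v-v_*|^2=|y|^2+|z|^2$, so the truncation inserts a factor at most $\min(1,n/|y|)$. Hence Lemma \ref{gainlem}(ii) and \eqref{loc} hold for $Q_n^+$ and $\nu_n$, uniformly in $n$. In particular, the truncated collision operator is a bounded quadratic map on $L^\infty_q$. The usual iteration along characteristics gives a nonnegative solution $f_n$ with $f_n,\nabla_{x,v}f_n\in L^\infty_q$. It persists as long as $\|f_n\|_q$ stays bounded, because the derivatives solve linear equations and $\del_xE_n=\kappa(\rho_n-m)$.

Fix $\theta\in(\frac4{q-2},1)$. By \eqref{loc} and Duhamel's formula, $S_n(t)=\sup_{[0,t]}\|f_n\|_q$ satisfies
\[
S_n(t)\le e^{q\omega t}\big(S_n(0)+\theta S_n(t)+CtS_n(t)^2\big).
\]
So $f_n$ is bounded in $L^\infty_q$ on an interval of the required kind. Let $f$ be a weak-$*$ limit. By (F3), velocity averages converge strongly. Thus $E_n\to E$ strongly and $f_n\otimes f_n\rightharpoonup f\otimes f$. We may pass to the limit in the weak formulation, and $f$ is a strong solution.

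\smallskip\noindent\emph{Uniqueness.}
We follow Di Blasio \cite{DB}. Let $\widetilde Q$ be the symmetric bilinear form of $Q$. For $F\ge0$, conservation of energy in collisions gives
\begin{equation}\label{DiB}
\int\widetilde Q(F,u)\operatorname{sign}(u)\jb v^2dv
\le\iint|v-v_*|\jb{v_*}^2F_*|u|\,dv_*dv\le C\|F\|_q\int\jb v|u|\,dv ,
\end{equation}
and the same holds for the truncated kernels.

Suppose that $\jb v^2\nabla_{x,v}f_0\in L^1$. We apply \eqref{DiB} to the equations of $\del_xf_n$ and $\nabla_vf_n$. This bounds $\|\jb v^2\nabla_{x,v}f_n\|_{L^1}$ uniformly in $n$. Therefore, for the solution $g$ constructed above, $\jb v^2\nabla_{x,v}g(t)$ is a finite measure, locally uniformly in $t$.

If $f$ is any strong solution with the same datum, then $u=f-g$ satisfies
\[
\Lambda u=\widetilde Q(f+g,u)-(E_f-E_g)\del_{v_1}g,\qquad\|E_f-E_g\|_{L^\infty}\le\kappa\|u\|_{L^1}.
\]
By \eqref{DiB} and Gronwall's lemma for $\|\jb v^2u\|_{L^1}$, we get $u=0$. When $\kappa=0$ the field term is absent, and no derivative of $g$ is needed.
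\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{s6}

We identify the weak limits, for both the nonlinear and the linearized equation, and then show that weak convergence implies uniform convergence. Fix $p\in(6,q)$. Constants may now depend on $p$ and on the bounds assumed in each statement.

\subsection{Weak limits}

\begin{proposition}\label{weak}
Let $f$ be a global strong solution and let $t_n\to\infty$. Then $f(t_n+\cdot)\rightharpoonup M$ weakly-$*$ on $\R\times\T\times\R^3$.
\end{proposition}

\begin{proof}
By \eqref{unif} and (F3), along a subsequence $f(t_n+\cdot)\rightharpoonup g$, with strong convergence of velocity averages and of the fields. The limit is bounded in $L^\infty_q$ and has the same mass, momentum and total energy as $f$. In this proof $\rho$ and $E$ denote its density and its field, which is Lipschitz in $x$. The dissipation on $[t_n-\tau,t_n+\tau]$ tends to zero for every $\tau$. By Proposition \ref{rate} and (F2), we have $\Lambda g=0$ and $d(g)=0$. So at almost every $(t,x)$, either $g=0$ or
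\[
g=\exp(a+b\cdot v-c|v|^2),\qquad c>0 .
\]

For almost every $v_\perp$, the slice $g(\cdot,v_\perp)$ is constant along the flow in the $(x,v_1)$-plane. So is any Borel function of finitely many slices. If such a function is bounded and independent of $v_1$, then it is annihilated by $\del_t+v_1\del_x$ for all $v_1$, and hence is constant. We apply this first to $\one_{g>0}$, and then to
\[
\arctan\big(\log g(t,x,v_1,v_\perp)-\log g(t,x,v_1,\tilde v_\perp)\big).
\]
It follows that $g>0$ and that $c$ and $b_\perp$ are constants.

Next we show that $a$ and $b_1$ are bounded. Put $u=b_1/2c$. For a small fixed $s>0$, the position at time $t-s$ of the characteristic through $(t,x,v)$ is a bi-Lipschitz function of $v_1$, uniformly in $(t,x)$. It covers $\T$ as $v_1$ ranges over $[0,2/s]$. Since $g$ is constant along characteristics, Jensen's inequality and the energy bound give
\[
\rho(t,x)\ge c'\int_\T(\rho\,e^{-2cu^2})(t-s,y)\,dy\ge c''>0 .
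\]
As $\rho$ and $\rho u^2$ are bounded above, $a$ and $b_1$ are bounded.

We may therefore expand $\Lambda\log g=0$ in powers of $v_1$, in the sense of distributions. This gives
\[
\del_xb_1=0,\qquad\del_tb_1+\del_xa=2cE .
\]
Integration in $x$ shows that $b_1$ is constant. The momentum vanishes, so $b=0$ and $\del_xa=2cE$. Since $\rho$ is a constant multiple of $e^a$,
\[
2c\int_\T E^2\,dx=\int_\T E\,\del_xa\,dx=-\kappa\int_\T(\rho-m)\,a\,dx\le0 .
\]
Thus $E=0$ and $\rho=m$. The value of the energy now gives $g=M$.
\end{proof}

\begin{proposition}\label{liou}
Let $h$ be bounded in $L^\infty_p$ for $t\le0$ and satisfy
\begin{equation}\label{lin}
\del_th+v_1\del_xh+\nu[M]h=Kh+\frac{e\,v_1}TM,\qquad
\del_xe=\kappa\int h\,dv,\qquad\int_\T e\,dx=0 .
\end{equation}
If $\iint(1,v,|v|^2)h\,dxdv=0$, then $h=0$.
\end{proposition}

\begin{proof}
We first show that $h$ has a Gaussian tail, by a splitting of the type used in \cite{GMM}. Define
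\[
\mathcal SF(t,x,v)=\int_0^\infty e^{-s\nu[M]}F(t-s,x-sv_1,v)\,ds,\qquad
\mathcal Bh=2\cdot\one_{|v|>R}\,Q^+(M,h).
\]
Then $h=\mathcal{SB}h+\mathcal SF_0$ with $|F_0|\le C_R\jb vM$. For large $R$, the operator $\mathcal{SB}$ is a strict contraction in $L^\infty_p$, by \eqref{lintail}. The identity $M'M'_*=MM_*$ and (F1) give
\[
Q^+(M,M^{3/4})(v)\le CM^{3/4}(v)\int\frac{M^{1/4}(w)}{|v-w|}\,dw\le CM^{3/4}(v).
\]
Since $\nu[M]\ge c\jb v$, the operator $\mathcal{SB}$ is also a strict contraction for the norm $\|M^{-3/4}h\|_{L^\infty}$ when $R$ is large. The Neumann series gives $|h|\le CM^{3/4}$.

Let $\hat h(t,v)$ and $\hat e(t)$ be the Fourier coefficients of index $j\in\mathbb Z$. Put
\[
\mathcal E(t)=\int\frac{|\hat h|^2}M\,dv+\frac{|\hat e|^2}{\kappa T},
\]
omitting the last term if $\kappa=0$. Then $\mathcal E$ is bounded, and
\[
\mathcal E'=-2\big(\hat h,(\nu[M]-K)\hat h\big)_{L^2(M^{-1})}\le0 .
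\]
By (F5), the functions $K\hat h+\hat ev_1M/T$ stay in a compact subset of $L^2(M^{-1})$. By Duhamel's formula from $-\infty$, so does $\hat h(t)$. Along some sequence of times tending to $-\infty$, the translates of $\hat h$ therefore converge to a solution on which $\mathcal E$ is constant and equal to $\mathcal E(-\infty)$.

By (F5), this solution has the form $(a+b\cdot v+c|v|^2)M$. If $j=0$, it vanishes by the assumption on the moments. If $j\ne0$, then
\[
(\del_t+2\pi ijv_1)(a+b\cdot v+c|v|^2)=\hat ev_1/T .
\]
Comparing coefficients gives $c=0$, then $b=0$, and then $(4\pi^2j^2T+\kappa m)a=0$. In all cases $\mathcal E(-\infty)=0$, and so $\hat h=0$.
\end{proof}

\subsection{Uniform convergence}

Let $f_n$ be strong solutions of mass $m$ on $[-L_n,0]$, where $L_n\to\infty$, and let $0<\delta_n\le1$. The functions $h_n=(f_n-M)/\delta_n$ and $e_n=E_n/\delta_n$ satisfy
\begin{equation}\label{hn}
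\Lambda_nh_n+\nu[f_n]h_n=F_n:=Q^+(f_n+M,h_n)-\nu[h_n]M+\frac{e_nv_1}TM .
\end{equation}

\begin{proposition}\label{upgrade}
Suppose that $h_n$ is bounded in $L^\infty_p$ uniformly in $n$ and $t$, and that $h_n\rightharpoonup0$ weakly-$*$. Suppose also that \eqref{opt} holds for $f_n$ on every unit interval, with a fixed $c_0>0$. Then $\|h_n(0)\|_{L^\infty(|v|\le R)}\to0$ for every $R$.
\end{proposition}

\begin{proof}
The functions $F_n$ and $\nu[f_n]h_n$ are bounded in $L^\infty_{p-1}$. By (F3), velocity averages of $h_n$ tend to zero strongly in $L^2_{loc}$. This controls the last two terms of $F_n$.

For $\psi\in C_c^\infty(\R^3)$ we have
\[
\int Q^+(f_n+M,h_n)\psi\,dv=\iint(f_n+M)(v_*)\,h_n(v)\,\Psi(v,v_*)\,dv_*dv ,
\]
where $\Psi$ is continuous and $|\Psi|\le C|v-v_*|$. Approximating $\Psi$ by sums of tensor products, we see that this average also tends to zero strongly. By (F4), $Q^+(f_n+M,h_n)$ is bounded in $H^1_v$ uniformly in $(t,x)$. It follows that
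\[
F_n\to0\quad\text{in }L^1\big((-\tau,0)\times\T\times\R^3\big)\quad\text{for every }\tau .
\]

For every integer $\tau\geq1$, Duhamel's formula and \eqref{opt} give
\begin{equation}\label{duh}
|h_n|(t,X(t),V(t))\le Ce^{-c_0\tau}+\int_{t-\tau}^t|F_n|(s,X(s),V(s))\,ds .
\end{equation}
We integrate \eqref{duh} over a bounded set of phase space, and let $n\to\infty$ and then $\tau\to\infty$. Since the tails are uniformly small, $\|\jb vh_n(t)\|_{L^1}\to0$ uniformly on bounded time intervals. In particular $e_n\to0$ uniformly there. Also $\Lambda_n|h_n|\to0$ in $L^1$, by \eqref{hn}. Thus \eqref{flux} applies to $|h_n|$ on each unit interval and shows that
\[
\int_{-\tau}^0\varphi[|h_n|](s,X(s),V(s))\,ds\to0 ,
\]
uniformly over almost all characteristics with $|V(0)|\le R$.

Finally, Lemma \ref{gainlem}(iii) gives, for every $\eta\in(0,\frac12]$,
\[
|F_n|\le C\big(\eta^{1/2}+\eta^{-2}\varphi[|h_n|]+|e_n|\big).
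\]
Inserting this in \eqref{duh} with $t=0$, we obtain
\[
\limsup_{n\to\infty}\|h_n(0)\|_{L^\infty(|v|\le R)}\le Ce^{-c_0\tau}+C\tau\eta^{1/2}.
\]
We let $\eta\to0$ and then $\tau\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $t_n\to\infty$, and take $f_n=f(t_n+\cdot)$, $L_n=t_n/2$ and $\delta_n=1$. For large $n$, the hypotheses of Proposition \ref{upgrade} follow from Theorem \ref{thm1} and Propositions \ref{depth} and \ref{weak}. So $f(t)\to M$ uniformly on bounded sets of velocities. Since $p<q$, the bound \eqref{unif} then gives
\begin{equation}\label{conv}
\|f(t)-M\|_p\to0\qquad(t\to\infty).
\end{equation}

Fix $\frac4{p-2}<\theta_0<\theta<1$. We claim that there are $L$ and $\delta>0$, depending only on $p,m,T,\kappa$, with the following property. Every solution with the conserved quantities of $M$ satisfies
\begin{equation}\label{step}
\|f(t)-M\|_p\le\theta\sup_{[t-L,t]}\|f-M\|_p
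\end{equation}
whenever the supremum is at most $\delta$.

If this fails, there are solutions $f_n$ on $[-L_n,0]$, with $L_n\to\infty$, such that
\[
\delta_n:=\sup_{[-L_n,0]}\|f_n-M\|_p\to0,\qquad\|h_n(0)\|_p>\theta .
\]
Here $\|h_n(t)\|_p\le1$. Also $\nu[f_n]\ge(1-C\delta_n)\nu[M]$, so \eqref{opt} holds for large $n$. Any weak-$*$ limit $h$ of $h_n$ solves \eqref{lin}. Its mass and momentum vanish. Its energy vanishes as well, because the field energy of $f_n$ is $O(\delta_n^2)$. By Proposition \ref{liou}, $h=0$. By Proposition \ref{upgrade}, $h_n(0)\to0$ uniformly on bounded sets of velocities.

For large velocities we write
\[
Q^+(f_n+M,h_n)=2Q^+(M,h_n)+\delta_nQ^+(h_n,h_n).
\]
By \eqref{loc} and \eqref{lintail}, we have $\jb v^p|F_n|\le\theta_0\,\nu[f_n]$ for $|v|\ge R$, provided $R$ and $n$ are large. For $|v|\ge R+\omega$, Duhamel's formula on $[-1,0]$ gives
\[
\jb v^p|h_n(0)|\le e^{p\omega/R}\big(e^{-cR}+\theta_0\big).
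\]
The right side is less than $\theta$ for large $R$. This contradicts $\|h_n(0)\|_p>\theta$ and proves the claim.

By \eqref{conv} and \eqref{step}, the function $S(t)=\sup_{s\ge t}\|f(s)-M\|_p$ satisfies $S(t+L)\le\theta S(t)$ for all large $t$. Since $\|E\|_{L^\infty}\le C\|f-M\|_p$, we obtain \eqref{decay} with $\lambda=L^{-1}\log(1/\theta)$.
\end{proof}

\end{document}
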